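\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\cS{\mathcal S}
\newcommand\fq{\mathfrak q}
\newcommand\cc{\mathrm c}
\newcommand\eps{\varepsilon}
\newcommand\om{\omega}
\newcommand\La{\Lambda}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title[Trimmed Anderson models with singular distributions]
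{Optimal ground state lifting and localization for trimmed Anderson models
with singular distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Elgart and Klein showed that trimming a discrete Schr\"odinger operator on a
relatively dense set $\Gamma\subset\Z^d$ lifts its ground state energy, and
deduced localization for H\"older continuous random potentials carried by
$\Gamma$. We find the optimal exponential rate of the lifting. For $d\ge2$ we
prove Anderson localization and strong dynamical localization of all orders at
the bottom of the spectrum, at every disorder, in two settings. If $\Gamma$ is
periodic and the background potential is periodic off $\Gamma$, the single site
distributions need no regularity; they may be Bernoulli. If the distributions
are log-H\"older continuous of every order, the relatively dense set and the
bounded background are arbitrary. The main tools are a unique continuation
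principle on $\Gamma$ and a Wegner estimate for singular distributions with
superpolynomially small probability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $H=-\Delta+V$ act on $\ell^2(\Z^d)$, with
$(-\Delta u)(x)=\sum_{\norm{y-x}_1=1}(u(x)-u(y))$ and $V$ real and bounded.
Write $H^{(A)}$ for the restriction of $\chi_AH\chi_A$ to $\ell^2(A)$.
Following Elgart and Klein \cite{EK}, we call $H^{(\Gamma^\cc)}$ the
$\Gamma$-trimming of $H$ and denote the bottom of its spectrum by
$E_\Gamma(H)$. Thus $E_\emptyset(H)=\inf\sigma(H)$.

We improve both parts of \cite{EK}. We determine, on the exponential scale, how
small $E_\Gamma(H)-E_\emptyset(H)$ can be for relatively dense $\Gamma$. We then
prove localization for random potentials carried by $\Gamma$, including
Bernoulli potentials on an arbitrary periodic set in any dimension $d\ge2$.

\subsection{The optimal lifting of the ground state energy}

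Let $K,Q\in\N$. The \emph{$K$-cells} are the sets
$\{y\in\Z^d:\norm{y-\zeta}_\infty<K/2\}$ with $\zeta\in K\Z^d$. A set $\Gamma$ is
\emph{$(K,Q)$-relatively dense} if it has at least $Q$ points in every $K$-cell.
Put $\spr V=\sup V-\inf V$ and
\[
\delta_\Gamma(H)=E_\Gamma(H)-E_\emptyset(H),\qquad
\delta_\Gamma(H,t)=E_\emptyset(H+t\chi_\Gamma)-E_\emptyset(H).
\]
By the min-max principle, $\delta_\Gamma(H)\ge\delta_\Gamma(H,t)$ for all
$t\ge0$. For $(K,Q)$-relatively dense $\Gamma$, \cite[Theorem~1.3]{EK} gives
\begin{equation}\label{EKbound}
\delta_\Gamma(H)\ge\frac{Q}{2dK-1}\,(2d+1+\spr V)^{-(2dK-1)} .
\end{equation}
For $V=0$ there are bounds that are polynomial in $K$ \cite{EK,R}, and these
extend to general graphs \cite{LSS,LS}. In the presence of a potential the bound
has to be exponential, and we identify the correct base.

\begin{theorem}\label{thmlift}
Let $b>0$, and define $\alpha>0$ by $2d(\cosh\alpha-1)=b$.
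\begin{enumerate}[\upshape(i)]
\item There is $c=c(d,b)>0$ such that, if $\Gamma$ is $(K,Q)$-relatively dense
and $\spr V\le b$, then
\[
\delta_\Gamma(H,t)\ge c\,(1-e^{-t})\,Q\,K^{-d-1}e^{-2d\alpha K}
\quad\text{for all }t\ge0 .
\]
In particular $\delta_\Gamma(H)\ge cQK^{-d-1}e^{-2d\alpha K}$.
\item For every fixed $Q$, with the infimum taken over all such $\Gamma$ and $V$,
\[
\lim_{K\to\infty}\tfrac1K\log\inf\delta_\Gamma(H)=-2d\alpha .
\]
\end{enumerate}
\end{theorem}

So the base $2d+1+b$ in \eqref{EKbound} can be replaced by
$e^\alpha=1+\frac b{2d}+(\frac bd+\frac{b^2}{4d^2})^{1/2}$, which is less than
$2+\frac bd$ and tends to $1$ as $b\to0$, and by nothing smaller.
Theorem~\ref{thmlift} is proved in Section~\ref{seclift}.

\subsection{Localization and Wegner estimates without regularity}

\subsubsection{The models}

\begin{definition}
Let $\Gamma\subset\Z^d$ be relatively dense, possibly all of $\Z^d$. A
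\emph{$\Gamma$-trimmed Anderson model} is a random operator
\[
H_{\om,\lambda}=H_0+\lambda\sum_{\zeta\in\Gamma}\om_\zeta\chi_{\{\zeta\}},
\qquad H_0=-\Delta+V^{(0)},
\]
where $V^{(0)}$ is bounded, $\lambda>0$, and the $\om_\zeta$ are independent,
with laws $\mu_\zeta$ supported in a common interval $[0,M]$. We set
$E_0=E_\emptyset(H_0)$ and $S(t)=\sup_{\zeta,a}\mu_\zeta([a,a+t])$.
\end{definition}

Localization near $E_0$ at fixed disorder was proved by Rojas-Molina \cite{R}
for $V^{(0)}=0$ and regular distributions. In \cite[Theorem~1.9]{EK} it is proved
when $S(t)\le Ct^\theta$ and, in addition, the model is ergodic, or $V^{(0)}=0$,
or $\theta>d/2$. Elgart and Sodin \cite{ES} studied large disorder, again for
regular distributions.

Singular distributions call for other methods. In the continuum they were treated
by Bourgain and Kenig \cite{BK} and by Germinet and Klein \cite{GK}. On the
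lattice, with $\Gamma=\Z^d$ and $V^{(0)}=0$, localization at the spectral edge
for Bernoulli variables is due to Ding and Smart \cite{DS} for $d=2$, to Li and
Zhang \cite{LZ} for $d=3$, and to Li, Liu and Zhang \cite{LLZ} for all $d\ge2$.
Hurtado allowed the distribution to vary from site to site when $d=2,3$; see
\cite{H}. All of these lattice results need randomness at every site. We know of
no earlier result on localization at the bottom of the spectrum for Bernoulli
variables on a set such as $\Gamma=2\Z^d$, in any dimension $d\ge2$.

\subsubsection{The results}
We work under one of two hypotheses.
\begin{itemize}
\item[(P)] The functions $\chi_\Gamma$ and $\chi_{\Gamma^\cc}V^{(0)}$ are
$K_0\Z^d$-periodic for some $K_0\in\N$, and $S(t)<1$ for some $t>0$.
\item[(R)] For every $q$ we have $S(t)=O(\abs{\log t}^{-q})$ as $t\downarrow0$.
\end{itemize}
If $\mu_\zeta=\mu$ for all $\zeta$, the condition on $S$ in (P) says only that
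$\mu$ is not a point mass. So (P) holds for \emph{every} ergodic trimmed
Anderson model in the sense of \cite{EK}. On $\Gamma$ itself, (P) allows any
bounded background.

\begin{theorem}\label{thmloc}
Let $d\ge2$, and assume {\upshape(P)} or {\upshape(R)}. For every $\lambda>0$
there is $E_\lambda>E_0$ such that the following holds with $I=[E_0,E_\lambda]$.
Almost surely $H_{\om,\lambda}$ has pure point spectrum in $I$, with
exponentially decaying eigenfunctions. Moreover, for every $q>0$,
\begin{equation}\label{dynloc}
\E\Big\{\sup_{\abs f\le1}
\abs{\scal{\delta_x,(f\chi_I)(H_{\om,\lambda})\delta_y}}\Big\}
\le C_q(1+\norm{x-y}_\infty)^{-q}\quad\text{for all }x,y\in\Z^d,
\end{equation}
the supremum being over Borel functions.
\end{theorem}

If $V^{(0)}$ is periodic, $\mu_\zeta=\mu$ and $0\in\supp\mu$, then $E_0$ is
almost surely the bottom of the spectrum. A more general condition for this is
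given in \cite[Proposition~1.5]{EK}.

Case (R) removes the three alternative assumptions of \cite[Theorem~1.9]{EK}.
Case (P) is the main result. It is new even for $\Gamma=\Z^d$, in two respects.
First, it allows an arbitrary bounded background and site dependent laws in every
dimension $d\ge2$. Second, since the supremum in \eqref{dynloc} is at most $1$,
Minkowski's inequality gives
\[
\E\Big\{\sup_t\norm{\scal X^{ad}e^{-itH_{\om,\lambda}}
\chi_I(H_{\om,\lambda})\delta_0}^s\Big\}<\infty\quad\text{for all }a,s>0,
\]
where $X$ is the position operator. For the standard Bernoulli model,
\cite[Theorem~1.1]{LLZ} gives this for $s<p_0/(a+\frac12)$, with some
$p_0=p_0(d)$. The gain comes from the arbitrary exponent $q$ in the next theorem.
We write $B_L(x)=\{y\in\Z^d:\norm{y-x}_\infty\le L\}$ for real $L\ge0$.

\begin{theorem}\label{thmWeg}
In the setting of Theorem~\ref{thmloc}, for all $q>0$, $E\in I$, $x\in\Z^d$,
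$L\ge1$ and $0<\eta\le\frac12$ we have
\begin{gather}
\P\big\{\norm{(H_{\om,\lambda}-E)u}\le2e^{-L^{1/3}}
\text{ for some unit vector $u$ supported in }B_L(x)\big\}\le C_qL^{-q},
\label{Weg}\\
\E\scal{\delta_x,\chi_{[E-\eta,E+\eta]}(H_{\om,\lambda})\delta_x}
\le C_q\abs{\log\eta}^{-q}.\label{dos}
\end{gather}
\end{theorem}

For ergodic models, \eqref{dos} says that the integrated density of states is
log-H\"older continuous of every order in $I$. The general bound of Craig and
Simon \cite{CS} is the case $q=1$. Theorems~\ref{thmloc} and \ref{thmWeg} are
proved in Section~\ref{secAnd}. They do not cover Bernoulli variables on an
aperiodic set, and we leave that case open.

\subsubsection{The method}
Under (P) we need to know that an approximate eigenfunction is not too small at
many sites \emph{of $\Gamma$}. This is Theorem~\ref{thmUC}. For $\Gamma=\Z^d$ and
Bernoulli variables such a principle was proved in \cite{LLZ}, which is the
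closest earlier work. Our proof shares three ideas with it: cutting the solution
off where it has few large values, a volume count that makes a union bound over
all solutions affordable, and the Loomis--Whitney inequality. Martingale
arguments for fixed Cauchy data appear in \cite{LSZ}.

The two inputs that start the argument of \cite{LLZ} are lost under trimming. The
chain of large values given by the cone property (see \cite{LZ}) may avoid
$\Gamma$. Also, a random variable is made to act on a neighboring diagonal line,
and for $\Gamma=2\Z^d$ that line misses $\Gamma$. We replace the first input by a
closed equation on $\Gamma$. We replace the second by the observation that,
because of ground state lifting, the fundamental solution of the Cauchy problem
has a deterministic sign, and is not too small, in a solid cone.

The Wegner estimate uses free sites and a Sperner type bound, as in
\cite{BK,DS}, and a form of the Bernoulli decomposition of \cite{AGKW}. The new
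point is that we collect a separate Sperner factor from each of arbitrarily many
length scales. The multiscale analysis follows von Dreifus and Klein \cite{DK}.
Its initial estimate comes from lifting on a random relatively dense set, as was
done in the continuum in \cite{ST,MR}.

\section{The ground state energy}\label{seclift}

In this section we prove Theorem~\ref{thmlift}. The kernel of
$e^{-s(-\Delta+b)}$ is $p_s(x-y)$, where
\[
p_s(x)=e^{-2ds\cosh\alpha}\prod_{i=1}^dI_{x_i}(2s)
\]
and $I_j$ is the modified Bessel function, which decreases in $\abs j$. For any
$\beta$, the numbers $e^{\beta j-2s\cosh\beta}I_j(2s)$, $j\in\Z$, form the law of
the difference of two independent Poisson variables with means $se^{\pm\beta}$.

\begin{proof}[Proof of Theorem~\ref{thmlift}]
(i) Take $s=K/(2\sinh\alpha)$. For $\beta=\alpha$ the law above is the $K$-fold
convolution of a fixed law with mean one and full support. By the local central
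limit theorem its mass at $K$ is at least $cK^{-1/2}$. Hence
$p_s(x)\ge cK^{-d/2}e^{-d\alpha K}$ whenever $\norm x_\infty\le K$.

Since $E_\emptyset(H)\ge\inf V$, after subtracting a constant we may assume that
$E_\emptyset(H)=0$ and $V\le b$. By the Feynman--Kac formula,
$D=e^{-(2s+1)H}-e^{-(2s+1)(H+t\chi_\Gamma)}$ has nonnegative entries. Keep only
the loops at $x$ that stay at one point of $\Gamma$ during the time interval
$[s,s+1]$. Since $\abs{\Gamma\cap B_K(x)}\ge Q$, we get
\[
D(x,x)\ge(1-e^{-t})e^{-2d-b}\sum_{y\in\Gamma}p_s(x-y)^2
\ge c(1-e^{-t})QK^{-d}e^{-2d\alpha K}=:\eps .
\]
Thus $\scal{f,e^{-(2s+1)(H+t\chi_\Gamma)}f}\le1-\eps$ for every unit vector
$f\ge0$. The semigroup is positivity preserving, so such vectors compute its
norm. Therefore $(2s+1)\delta_\Gamma(H,t)\ge\eps$.

(ii) By (i), only an upper bound is needed. Fix $0<\beta<\alpha$. Let
$V=b\chi_{B_R(x_K)^\cc}$, where $x_K=\lfloor K/2\rfloor(1,\dots,1)$ and $R$ is so
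large that $E:=E_\emptyset(H)<b-2d(\cosh\beta-1)$. Then $E$ lies below the
essential spectrum, and a normalized ground state satisfies
$\psi=b(-\Delta+b-E)^{-1}\chi_{B_R(x_K)}\psi$. Integrate $e^{sE}p_s$ over $s>0$
and use $I_j(2s)\le e^{2s\cosh\beta-\beta\abs j}$. This gives
$\abs{\psi(x)}\le Ce^{-\beta\norm{x-x_K}_1}$, with $C$ independent of $K$.

For large $K$, form $\Gamma$ by taking in each $K$-cell $Q$ points within
$\ell^1$-distance $Q$ of the corner farthest from $x_K$. Then
$\norm{y-x_K}_1\ge d(K-1)-Q$ for $y\in\Gamma$, so
$\norm{\chi_\Gamma\psi}^2\le CK^{d-1}e^{-2d\beta K}$. As $(H-E)\psi=0$,
\[
\scal{\chi_{\Gamma^\cc}\psi,(H-E)\chi_{\Gamma^\cc}\psi}
=\scal{\chi_\Gamma\psi,(H-E)\chi_\Gamma\psi}\le(4d+b)\norm{\chi_\Gamma\psi}^2 .
\]
Hence $\delta_\Gamma(H)\le CK^{d-1}e^{-2d\beta K}$ for large $K$. Now let
$\beta\uparrow\alpha$.
\end{proof}

\section{Unique continuation on the set \texorpdfstring{$\Gamma$}{Gamma}}
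\label{secUC}

The following conventions hold for the rest of the paper. We have $d\ge2$. We
absorb $\lambda$ into the random variables, write $H_\om$ for the operator, and
assume $M\ge1$. Under (P) or (R) there is $\rho\in(0,1)$ with
\begin{equation}\label{nondeg}
\P\{\abs{\om_\zeta-a}\ge\rho\}\ge\rho\quad\text{for all }\zeta\in\Gamma,\ a\in\R .
\end{equation}
The complement of a line $\mathcal L=x+\Z e_1$ is $(3,1)$-relatively dense. So
Theorem~\ref{thmlift} gives $\gamma\in(0,1]$ such that
$H_0+\chi_\Gamma\ge E_0+2\gamma$ and $H_0^{(\mathcal L)}\ge E_0+2\gamma$ for all
such lines. Consequently
\begin{equation}\label{gap}
H_\om-E+\chi_\Gamma\ge\gamma\quad\text{and}\quad
H_\om^{(\mathcal L)}-E\ge\gamma\qquad\text{for }E\in I_*:=[E_0,E_0+\gamma].
\end{equation}

Functions are real, $\norm\cdot$ is the $\ell^2$ norm or the operator norm, and
$\abs u_A=\sup_A\abs u$. Distances in $\Z^d$ are taken in $\norm\cdot_\infty$.
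Constants, and the meaning of ``large'', may depend on the model but not on
$E\in I_*$ or on positions in $\Z^d$. The finite volume events below are
semialgebraic in finitely many variables, hence measurable. Ties in choices are
broken lexicographically.

In this section we assume (P), fix $E\in I_*$, and prove the following theorem.
Set $\theta(r)=\exp(-r\log^2r)$.

\begin{theorem}\label{thmUC}
Let $x_0\in\Gamma$, let $r$ be large, and put $B=B_r(x_0)$. Outside an event of
probability at most $\exp(-\frac14\log^2r)$, every $u\colon\Z^d\to\R$ with
\[
\abs u_B\le1,\qquad\abs{u(x_0)}\ge e^{-r},\qquad\abs{(H_\om-E)u}_B\le\theta(r)
\]
satisfies $\abs{u(x)}\ge\theta(r)$ for at least $r^d(\log r)^{-5d^2}$ sites
$x\in\Gamma\cap B$.
\end{theorem}

\subsection{A closed equation on \texorpdfstring{$\Gamma$}{Gamma}}

Write $x=(x_1,x^\perp)$ and regard $x_1$ as time. We write $y\prec x$ if $y\ne x$
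and $\norm{x^\perp-y^\perp}_1\le x_1-y_1$. This is a strict partial order. Let
$\kappa=K_0^d$ and $\nu=2\kappa$, so that $\Gamma+\kappa e_1=\Gamma$.

\begin{lemma}\label{lemT}
There are $C_0\ge2$ and an operator on functions $v\colon\Gamma\to\R$ of the form
\begin{equation}\label{T}
(T_\om v)(x)=v(x)-\sum_{y\in\Gamma:\ y\prec x,\ x_1-y_1\le\nu}c(x,y)v(y),
\qquad\sum_y\abs{c(x,y)}\le C_0,
\end{equation}
where $c(x,y)$ depends on $\om$ only through $\om_y$, with these properties.
\begin{enumerate}[\upshape(a)]
\item $\abs{T_\om(u|_\Gamma)(x)}\le C_0\abs{(H_\om-E)u}_{B_\nu(x)}$ for all
$u\colon\Z^d\to\R$ and $x\in\Gamma$.
\item If $x\in\Gamma$ and $(T_\om v)(x+\nu e_1)=0$, there is $y\in\Gamma$ with
$y\succ x$, $y_1\le x_1+\nu$ and $\abs{v(y)}\ge\abs{v(x)}/C_0$.
\item Let $\om$ and $\tilde\om$ differ only at $z$. Suppose that
$T_\om v=T_{\tilde\om}\tilde v$, and that $v$ and $\tilde v$ vanish at all
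sufficiently negative times. If $y\in\Gamma$ and
$y_1-z_1>\norm{y^\perp-z^\perp}_1$, then
\[
\tilde v(y)-v(y)=(-1)^{\norm{y^\perp-z^\perp}_1}(\tilde\om_z-\om_z)\,v(z)\,R(y)
\quad\text{with}\quad R(y)\ge\gamma^{y_1-z_1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $H_\om-E=\mathsf A+W_\om$, where
$\mathsf A=-\Delta+\chi_{\Gamma^\cc}V^{(0)}-E$ is periodic and the potential
$W_\om$ is supported in $\Gamma$. To a periodic operator $\mathsf B$ of finite
range associate the $\kappa\times\kappa$ matrix of Laurent polynomials
\[
\hat{\mathsf B}(w)_{[x],[y]}=\sum_{y'\in[y]}\mathsf B(x,y')w^{y'-x},
\qquad[x],[y]\in\Z^d/K_0\Z^d .
\]
This is an algebra isomorphism onto the matrices whose $([x],[y])$ entry contains
only monomials $w^h$ with $h\in[y-x]$. Expanding over permutations shows that
$(\det\hat{\mathsf A})\mathrm{Id}$ and the adjugate of $\hat{\mathsf A}$ are of
this kind. Let $\mathsf P$ and $\mathsf Q$ be the corresponding operators. Then
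$\mathsf{QA}=\mathsf P$ and $(\mathsf Pu)(x)=\sum_{h\in K_0\Z^d}p_hu(x+h)$.

The entries of $\hat{\mathsf A}$ are linear combinations of $1$ and the
$w_j^{\pm1}$. Hence $p_h=0$ for $\norm h_1>\kappa$, and $\mathsf Q(x,y)=0$ for
$\norm{x-y}_1>\kappa-1$. The coefficient of $w_1$ in $\hat{\mathsf A}$ is minus a
permutation matrix, and so is that of $w_1^{-1}$. Thus
$\abs{p_{\pm\kappa e_1}}=1$. Extend $v$ by zero and define
\[
(T_\om v)(x)=p_{\kappa e_1}\big((\mathsf P+\mathsf QW_\om)v\big)(x-\kappa e_1),
\qquad x\in\Gamma .
\]
This involves only sites $y$ with $\norm{y-x+\kappa e_1}_1\le\kappa$, and these
satisfy $x-\nu e_1\preceq y\preceq x$. The coefficient of $v(x)$ is $1$, and that
of $v(x-\nu e_1)$ is $\pm1$. This gives \eqref{T} and (b). Since $\mathsf P$
commutes with $\chi_\Gamma$ and $W_\om=W_\om\chi_\Gamma$,
\begin{equation}\label{intertwine}
T_\om(u|_\Gamma)(x)=p_{\kappa e_1}\big(\mathsf Q(H_\om-E)u\big)(x-\kappa e_1),
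\end{equation}
which gives (a).

For (c), put $t=\tilde\om_z-\om_z$. Let $G$ be the solution of
$(H_{\tilde\om}-E)G=-\delta_z$ on $\Z^d$ that vanishes at times $\le z_1$. By
\eqref{intertwine}, $T_{\tilde\om}(v+tv(z)G|_\Gamma)=T_\om v$. Since \eqref{T}
can be solved recursively in time, $\tilde v=v+tv(z)G|_\Gamma$. The function
$R(y)=(-1)^{\norm{y^\perp-z^\perp}_1}G(y)$ satisfies
\[
R(y+e_1)+R(y-e_1)-a(y)R(y)=J(y),\qquad
J(y):=\delta_z(y)+\sum_{j\ge2}\sum_\pm R(y\pm e_j),
\]
where $a(y)$ is the diagonal entry of $H_{\tilde\om}-E$. Solving this along the
line through $y$ gives
\[
R(y)=\sum_{i\ge1}D_i(y)\,J(y-ie_1).
\]
Here $D_1=1$, and $D_i(y)$ is the determinant of the restriction of
$H_{\tilde\om}-E$ to $\{y-e_1,\dots,y-(i-1)e_1\}$. By \eqref{gap},
$D_i\ge\gamma^{i-1}$. Induction on $y_1$ now gives $R\ge0$. It follows that
$R(z+ie_1)\ge\gamma^{i-1}$ for $i\ge1$, and that $R(y+e_1\pm e_j)\ge R(y)$ for
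$j\ge2$. These two inequalities yield the lower bound in (c).
\end{proof}

For finitely supported $f$, let $T_\om^{-1}f$ be the solution of $T_\om v=f$ that
vanishes at sufficiently negative times. Its value at $x$ depends only on the
$\om_z$ with $z\prec x$. By \eqref{T}, if $f$ is supported in a box $B'$ of
radius $2r\ge1$, then
\begin{equation}\label{growth}
\abs{T_\om^{-1}f}_{\Gamma\cap B'}\le e^{C_1r}\sup\abs f .
\end{equation}

\subsection{Propagation from block to block}

Let $n$ be a large integer, $k=n^2$ and $D=30d$. For $a\in\Z^d$ put
\begin{gather*}
\square_a=\Gamma\cap(ka+[0,k)^d),\qquad\square_a^+=\Gamma\cap B_{Dk}(ka),\\
U_a=\{z\in\square_a^+:z_1\ge k(a_1+1)\}.
\end{gather*}
Let $\mathcal H$ consist of $20de_1$ and the vectors $20de_1+e_j$, $1\le j\le d$.

\begin{lemma}\label{lemprop}
Let $a\in\Z^d$ and $h\in\mathcal H$. Let $f$ be a nonrandom, finitely supported
function that vanishes on $\square_a^+$, and let $v=T_\om^{-1}f$. For any fixed
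values of the variables outside $U_a$,
\[
\P\big\{\abs v_{\square_{a+h}}<e^{-C_2k}\abs v_{\square_a}\big\}\le e^{-n}.
\]
\end{lemma}

\begin{proof}
The restriction of $v$ to $\square_a$ is not random. Let $\abs v$ attain its
maximum over $\square_a$ at $x_*$. We may assume $v(x_*)\ne0$. All sites used
below are $\succeq x_*$ and have time less than $k(a_1+h_1+1)$. They lie in
$B_{(20d+3)k}(ka)$, so Lemma~\ref{lemT}(b) applies at each of them. Let
$\Pi_t=\{x\in\Gamma:t-\nu<x_1\le t\}$. Iterating Lemma~\ref{lemT}(b), we see that
for such a site $x$ and such a time $t\ge x_1$,
\begin{equation}\label{chain}
\text{there is $y\in\Pi_t$ with $y\succeq x$ and }
\abs{v(y)}\ge C_0^{-(t-x_1)}\abs{v(x)} .
\end{equation}
Let $\mathcal F_t$ be generated by the variables at times $<t$. It determines $v$
at times $\le t$.

\emph{Step 1: aiming at one site.} Let $t\ge k(a_1+1)$, $x\in\Pi_t$ and
$y\in\Pi_{t+n}$, with $\norm{y^\perp-x^\perp}_1\le n/4$. Put
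$\beta=\frac\rho2(\gamma/C_0)^n$. We claim that
\begin{equation}\label{onestep}
\P\{\abs{v(y)}<\beta\abs{v(x)}\mid\mathcal F_t\}\le Cn^{-1/2}.
\end{equation}
Fix all variables except those in
$\Sigma=\{z\in\Gamma:z\succ x,\ t\le z_1\le t+n/4\}$, a subset of $U_a$. This
fixes $v(x)$, and by scaling $f$ we may assume $\abs{v(x)}=1$. For $z\in\Sigma$
we have $\norm{y^\perp-z^\perp}_1\le n/2+\nu<y_1-z_1\le n$, so
Lemma~\ref{lemT}(c) applies.

At each time, mark the first site of $\Sigma$ where $\abs v\ge C_0^{-n}$, if there
is one. By \eqref{chain}, the number of marked sites is between $n/(5\nu)$ and
$n$. Set $\sigma_z=(-1)^{\norm{y^\perp-z^\perp}_1}\sgn v(z)$ if $z$ is marked,
and $\sigma_z=0$ otherwise. Then $\sigma_z$ depends only on variables at times
$<z_1$.

Let $\om'$ be an independent copy of $\om$. Let $\om^z$ be $\om$ with $\om_z$
replaced by $\om'_z$, and let $s_z=\sgn(\om_z'-\om_z)$. Let $F(\om)$ be the point
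of $[-2,2]$ nearest to $v(y)/\beta$. By Lemma~\ref{lemT}(c), the quantity
$\sigma_zs_z(F(\om^z)-F(\om))$ is nonnegative. It is at least $1$ if
$\abs{v(y)}<\beta$, $z$ is marked, and $\abs{\om_z'-\om_z}\ge\rho$.

Exchanging $\om_z$ and $\om_z'$ preserves the measure and reverses $s_z$. It
fixes the other $s_{\tilde z}$, and every $\sigma_{\tilde z}$ with
$\tilde z_1\le z_1$. So the variables $\sigma_zs_z$ are orthogonal, and by
\eqref{nondeg},
\[
\frac{\rho n}{5\nu}\,\P\{\abs{v(y)}<\beta\}
\le\sum_{z\in\Sigma}\E\,\sigma_zs_z\big(F(\om^z)-F(\om)\big)
=-2\,\E\Big\{F\sum_{z\in\Sigma}\sigma_zs_z\Big\}\le4\sqrt n .
\]
This is \eqref{onestep}.

\emph{Step 2: steering.} Let $n'=(h_1-1)n+1$ and $t_i=k(a_1+1)+in$, so that
$t_{n'}=k(a_1+h_1)+n$. We construct $\mathcal F_{t_i}$-measurable sites
$x^{(i)}\in\Pi_{t_i}$ for $0\le i\le n'$. Obtain $x^{(0)}$ from $x_*$ by
\eqref{chain}. Let $o$ be the center of the cube $k(a+h)+[0,k)^d$, and let
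$g=(o-x^{(0)})^\perp/n'$. Then $\norm g_1\le2dk/n'\le n/9$.

Given $x^{(i)}$, use periodicity to pick $y\in\Pi_{t_{i+1}}$ with
$\norm{(y-x^{(i)})^\perp-g}_1\le dK_0$. If
$\abs{v(y)}\ge\beta\abs{v(x^{(i)})}$, set $x^{(i+1)}=y$. Otherwise call the step
a miss, and obtain $x^{(i+1)}$ from $x^{(i)}$ by \eqref{chain}; in that case
$\norm{(x^{(i+1)}-x^{(i)})^\perp-g}_1\le2n$. Either way $\abs v$ loses at most a
factor $e^{Cn}$. Hence $\abs{v(x^{(n')})}\ge e^{-C_2k}\abs v_{\square_a}$.

If there are at most $n/10$ misses, then
$\norm{(x^{(n')}-o)^\perp}_1\le k/5+n'dK_0<k/4$, so
$x^{(n')}\in\square_{a+h}$. By \eqref{onestep}, the probability of more misses is
at most $2^{n'}(Cn^{-1/2})^{n/10}\le e^{-n}$.
\end{proof}

\subsection{All solutions at once}

The next lemma bounds the total variation of $\log\abs v$, read on blocks, in
terms of the number of sites where $v$ fails to solve the equation.

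\begin{lemma}\label{lemvar}
Let $x_0\in\Z^d$, let $r$ be large, and take $n=\lceil\log^2r\rceil$. Outside an
event of probability at most $e^{-n/4}$, the following holds for all
$v\colon\Gamma\to[-1,1]$ supported in $B_r(x_0)$ and all integers
$\tau\in[r,r^2]$. If
\[
Z=\{x\in\Gamma:\abs{T_\om v(x)}>e^{-\tau-C_1r}\},\qquad
\psi(a)=\max\{0,\tau+\log\abs v_{\square_a}\},
\]
then
\[
\sum_{j=1}^d\sum_{a\in\Z^d}\abs{\psi(a+e_j)-\psi(a)}
\le Ck\abs{\supp\psi}+C\tau\abs Z\log r .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the exceptional event.} A \emph{pattern} of length $N$ consists of:
\begin{itemize}
\item a vector $h\in\mathcal H$ and a set $Z\subset\Gamma\cap B_{2r}(x_0)$ with
$1\le\abs Z\le N$;
\item distinct points $a^1,\dots,a^N\in\Z^d$, congruent modulo $4D\Z^d$ and with
nondecreasing first coordinates, such that $\square_{a^i}$ meets $B_r(x_0)$ and
$\square^+_{a^i}\cap Z=\emptyset$;
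\item numbers $\vartheta_1,\dots,\vartheta_N$ of the form $e^{-j}$, with $j$ an
integer in $[0,r^2]$.
\end{itemize}
There are at most $r^{CN}$ patterns of length $N$. Fix one, and define quadratic
forms on $\R^Z$ by
\[
\fq_0(f)=\norm f^2,\qquad
\fq_i(f)=\fq_{i-1}(f)+\vartheta_i^{-2}\sum_{x\in\square_{a^i+h}}(T_\om^{-1}f)(x)^2 .
\]
Let $f_i$ maximize $\abs{T_\om^{-1}f}_{\square_{a^i}}$ subject to
$\fq_{i-1}(f)=1$. Say that $i$ \emph{fails} if
\[
\abs{T_\om^{-1}f_i}_{\square_{a^i+h}}<e^{-C_2k}\abs{T_\om^{-1}f_i}_{\square_{a^i}} .
\]

No site of $U_{a^i}$ precedes a site of $\square_{a^i}$. Nor does one precede a
site of $\square^+_{a^j}\supset\square_{a^j}\cup\square_{a^j+h}$ with $j<i$.
Indeed, if $z\in U_{a^i}$, $y\in\square^+_{a^j}$ and $z\prec y$, then
$\norm{y-z}_\infty=y_1-z_1\le Dk$. This would give $\norm{a^i-a^j}_\infty\le3D$,
which is impossible. So $f_i$, and whether each $j<i$ fails, are determined by
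the variables outside $U_{a^i}$.

By Lemma~\ref{lemprop} and successive conditioning, any $s$ given indices all
fail with probability at most $e^{-ns}$. Therefore, outside an event of
probability at most $\sum_{N\ge1}r^{CN}2^Ne^{-nN/2}\le e^{-n/4}$, fewer than half
of the indices fail in every pattern. We work outside this event.

\emph{Step 2: counting drops of $\psi$.} Given $v$ and $\tau$, let
$f=\chi_ZT_\om v$ and $\tilde v=T_\om^{-1}f$. By \eqref{growth},
$\abs{v-\tilde v}\le e^{-\tau}$ on $\Gamma\cap B_{2r}(x_0)$. If $Z=\emptyset$ then
$\psi=0$, so assume $Z\ne\emptyset$. We claim that, for a suitable $C_3$ and all
$h\in\mathcal H$,
\begin{equation}\label{weak}
\abs{\{a:\psi(a)-\psi(a+h)\ge g\}}\le C\tau\abs Z/g
\qquad\text{for }C_3k\le g\le\tau .
\end{equation}

At most $C\abs Z$ points $a$ have $\square_a^+\cap Z\ne\emptyset$. Split the other
points counted in \eqref{weak} into classes modulo $4D\Z^d$. It suffices to bound
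the size $N$ of a class with $N\ge\abs Z$. Such a class defines a pattern, with
$\vartheta_i=\exp(\lfloor\psi(a^i+h)\rfloor-\tau)\ge e^{-\tau}$. We have
\[
\abs{\tilde v}_{\square_{a^i+h}}\le4\vartheta_i,\qquad
\abs{\tilde v}_{\square_{a^i}}\ge(e^g-1)\vartheta_i .
\]
The first inequality and $\abs f\le1+C_0$ give $\fq_i(f)\le r^C$ for all $i$. The
second then gives
$\abs{T_\om^{-1}f_i}_{\square_{a^i}}\ge r^{-C}(e^g-1)\vartheta_i$. So if $i$ does
not fail and $C_3$ is large enough,
\[
\fq_i(f_i)\ge e^{-2C_2k}r^{-2C}(e^g-1)^2\ge e^g=e^g\,\fq_{i-1}(f_i).
\]
As $\fq_i\ge\fq_{i-1}$, this implies $\det\fq_i\ge e^g\det\fq_{i-1}$. Thus
$\det\fq_N\ge e^{gN/2}$. On the other hand, \eqref{growth} gives
$\fq_N\le e^{C\tau}\fq_0$, so $\det\fq_N\le e^{C\tau\abs Z}$. This proves
\eqref{weak}.

Since $0\le\psi\le\tau$, integrating \eqref{weak} over $g$ gives
\[
\sum_a\big(\psi(a)-\psi(a+h)\big)_+\le C_3k\abs{\supp\psi}+C\tau\abs Z\log r .
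\]
The negative parts have the same sum, because $\psi$ has finite support. Each
$e_j$ is a difference of two elements of $\mathcal H$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmUC}]
We work outside the event of Lemma~\ref{lemvar}. Let $J=\lceil4d\log r\rceil$,
$G=\lceil(C_1+1)r\rceil$, and
\[
A_j=\{x\in\Gamma\cap B_{jr/J}(x_0):\abs{u(x)}\ge e^{-2jG}\},\qquad1\le j\le J .
\]
These sets increase, contain $x_0$, and have fewer than $2^{J-1}$ points. Hence
$\abs{A_{j+1}}\le2\abs{A_j}$ for some $j<J$. By the pigeonhole principle there is
$\varrho$ such that the shell $\{y:\abs{\norm{y-x_0}_\infty-\varrho}\le2\nu\}$
lies in $B_{(j+1)r/J}(x_0)\setminus B_{jr/J}(x_0)$ and contains at most
$CJ\abs{A_j}/r$ points of $A_{j+1}$.

Apply Lemma~\ref{lemvar} to $v=(\chi_{B_\varrho(x_0)}u)|_\Gamma$ and
$\tau=(2j+1)G\le Cr\log r$. If $B_\nu(x)$ lies inside or outside
$B_\varrho(x_0)$, then $\abs{T_\om v(x)}\le C_0\theta(r)$ by Lemma~\ref{lemT}(a),
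so $x\notin Z$. Otherwise $B_\nu(x)$ lies in the shell. If it also misses
$A_{j+1}$, then $\abs{T_\om v(x)}\le(1+C_0)e^{-\tau-G}$, and again $x\notin Z$.
Thus $\abs Z\le CJ\abs{A_j}/r$.

Moreover $\abs{\supp\psi}\le\abs{A_{j+1}}$, and $\psi\ge G\ge r$ on at least
$k^{-d}\abs{A_j}$ points. We use the discrete Sobolev (Loomis--Whitney)
inequality $\norm\psi_{d/(d-1)}\le\sum_i\norm{\psi(\cdot+e_i)-\psi}_1$, valid for
finitely supported $\psi$ on $\Z^d$. It yields
\[
r\,(k^{-d}\abs{A_j})^{1-1/d}\le C(k+\log^3r)\abs{A_j}\le Ck\abs{A_j}.
\]
So $\abs{A_j}\ge cr^dk^{-d^2}\ge r^d(\log r)^{-5d^2}$. Finally,
$\abs u\ge e^{-2JG}\ge\theta(r)$ on $A_j$.
\end{proof}

\section{Trimmed Anderson models}\label{secAnd}

In this section we prove Theorems~\ref{thmloc} and \ref{thmWeg}. We use
definitions that do not refer to boundary conditions.

\begin{definition}
A site $x$ is \emph{$(E,L,m)$-good} if, for all $u\colon\Z^d\to\R$,
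\begin{equation}\label{good}
\abs{u(x)}\le e^{\sqrt L}\abs{(H_\om-E)u}_{B_L(x)}+e^{-mL}\abs u_{B_{L+1}(x)},
\end{equation}
and \emph{$(E,L,m)$-bad} otherwise. The box $B_L(x)$ is \emph{$E$-resonant} if
the event in \eqref{Weg} occurs.
\end{definition}

Both notions depend only on the variables in $B_L(x)$. Throughout this section,
\[
\ell=L^{1/100},\qquad p=300d,\qquad m_*(\ell)=\exp(-(\log\ell)^{2/3}).
\]
Note that $\ell^{-p}=L^{-3d}$, and that $m_*(\ell)$ decays more slowly than any
power of $L$. Let $L$ be large, $m\ge m_*(\ell)$, and $m'=m\ell/(\ell+1)$. If all
sites of $B_s(x)$ are $(E,\ell,m)$-good, then $\lfloor s/(\ell+1)\rfloor+1$
iterations of \eqref{good} give
\begin{equation}\label{iter}
\abs{u(x)}\le2e^{\sqrt\ell}\abs{(H_\om-E)u}_{B_{s+\ell}(x)}
+e^{-m's}\abs u_{B_{s+\ell+1}(x)} .
\end{equation}

\subsection{The Wegner estimate}

\begin{proposition}\label{propWeg}
Assume {\upshape(P)} or {\upshape(R)}. For every $q>0$ there is $L(q)$ with the
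following property. Let $L\ge L(q)$, $E\in I_*$ and $m_*(\ell)\le m\le1$. Suppose
that every site is $(E,\ell,m)$-bad with probability at most $\ell^{-p}$. Then
every box $B_L(x_0)$ is $E$-resonant with probability at most $L^{-q}$.
\end{proposition}

The proof uses a Sperner type bound for matrices, which needs no separation of
eigenvalues. For $\eps\in\{0,1\}^{\cS}$, let $\eps^x$ be $\eps$ with the
coordinate $x$ flipped, and write $\nabla_x\Phi(\eps)=\Phi(\eps^x)-\Phi(\eps)$.

\begin{lemma}\label{lemSp}
Let $\cS$ be finite, $a>0$ and $0<\eta\le\frac12$. Let $\Phi$ map
$\{0,1\}^{\cS}$ to the real symmetric $n\times n$ matrices of norm at most
$1/\eta$. Suppose that, for each $x$, the matrices $\nabla_x\Phi(\eps)$ with
$\eps_x=0$ have rank at most one and are either all $\ge0$ or all $\le0$. Let
$\mathcal R$ be the set of $\eps$ for which some unit vector $w$ satisfies
\[
\norm{\Phi(\eps)w}\le\eta\quad\text{and}\quad
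\abs{\scal{w,\nabla_x\Phi(\eps)w}}\ge2\sqrt\eta
\ \text{ for at least $a$ sites }x\in\cS .
\]
Then $2^{-\abs\cS}\abs{\mathcal R}\le12n\sqrt{\abs\cS}/a$.
\end{lemma}

\begin{proof}
Exchanging $0$ and $1$ in some coordinates, we may assume that $\Phi$ is
increasing. Let $\varphi(t)=\frac12\log(1+t^2/\eta^2)$,
$\tilde\varphi(t)=\varphi(t)\sgn t$, and $F=\tr\tilde\varphi(\Phi)$. Then $F$ is
increasing and $\abs F\le3n\log(1/\eta)$. A flip moves all ordered eigenvalues in
the same direction, and $\abs{\varphi'}=\tilde\varphi'$. Hence
$\abs{\nabla_xF}\ge\nabla_x\tr\varphi(\Phi)$.

Let $\eps\in\mathcal R$, let $x$ be one of the sites in the statement, and write
$\nabla_x\Phi(\eps)=\pm vv^T$. Put $y=(\Phi(\eps)-i\eta)^{-1}v$. Then
$2\sqrt\eta\le\scal{w,v}^2\le2\eta^2\norm y^2$, so
\[
\nabla_x\tr\varphi(\Phi)(\eps)=\log\abs{1\pm\scal{v,y}}
\ge\log\abs{\operatorname{Im}\scal{v,y}}=\log(\eta\norm y^2)
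\ge\tfrac12\log(1/\eta).
\]
Now use the usual bound on the total influence of a monotone function. With $\E$
the uniform average,
\[
\sum_x\E\abs{\nabla_xF}=2\,\E\Big\{F\sum_x(2\eps_x-1)\Big\}
\le6n\sqrt{\abs\cS}\,\log(1/\eta).
\]
The left side is at least $2^{-\abs\cS}\abs{\mathcal R}\,\frac a2\log(1/\eta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propWeg}]
Let $\eta=2e^{-L^{1/3}}$. Under (R) we use \cite[Theorem~1.6]{EK}: for
$E_1\in(E_0,E_\Gamma(H_0))$ there is $C$ such that
$\E\tr\chi_{I'}(H_\om^{(B)})\le CS(\abs{I'})\abs B$ for all boxes $B$ and all
closed intervals $I'\subset(-\infty,E_1]$. Take $E_1=E_0+\frac32\gamma$. If
$B=B_L(x_0)$ is $E$-resonant, then $H_\om^{(B)}$ has an eigenvalue within $\eta$
of $E$. This has probability at most $CL^dS(2\eta)\le L^{-q}$ for large $L$.

Now assume (P). Let $\La=B_{2L}(x_0)$, $N=\lceil q\rceil+1$, $J=40N$ and
$\beta=1/(40J)$. For $1\le j\le J$ put
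\[
r_j=L^{1/5+2j\beta},\qquad r_j'=L^{-\beta}r_j,\qquad\theta_j=\theta(r_j).
\]
Thus $r_J=L^{1/4}$ and $r'_{j+1}=L^\beta r_j$. In this proof ``good'' means
$(E,\ell,m)$-good, and $L$ is large depending on $q$.

\emph{Step 1: free sites.} Let $\om'$ be an independent copy of $\om$. Call a
site \emph{stable} if it is good for $\om$ and for each configuration obtained by
replacing a single $\om_y$ with $\om'_y$. Stability of $x$ depends only on the
variables in $B_\ell(x)$, and it fails with probability at most
$(3\ell)^d\ell^{-p}$. So the probability that $\La$ contains $N$ unstable sites
at mutual distances $>2\ell$ is at most
$(\abs\La(3\ell)^dL^{-3d})^N\le L^{-N}$. If it does not, $N-1$ boxes of radius
$2\ell$ cover the unstable sites of $\La$.

A \emph{datum} consists of points $y^1\in\Gamma\cap B_L(x_0)$ and
$y^2,\dots,y^N\in\La$, and of cosets $\mathcal C_1,\dots,\mathcal C_J$ of
$\lceil3\ell\rceil\Z^d$. There are at most $(5L)^{dN}(4\ell)^{dJ}$ data. For each
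of them put
\[
X=\La\cap\bigcup_iB_{2\ell}(y^i),\qquad
\cS_j=\{x\in\Gamma\cap\mathcal C_j\cap B_{r_j}(y^1):\dist(x,X)>r_j'\}.
\]
Let $\mathcal E$ be the event that all sites of $\La\setminus X$ are stable and
that some unit vector $u$, supported in $B_L(x_0)$, has these properties:
\begin{enumerate}[(i)]
\item $\norm{(H_\om-E)u}\le\eta$ and $\abs{u(y^1)}\ge L^{-d}$;
\item for each $j$, at least $r_j^d\ell^{-2d}$ sites $x\in\cS_j$ satisfy
$\abs{u(x)}\ge\theta_j$ and $\abs{\om_x-\om_x'}\ge\rho$.
\end{enumerate}
We claim that
\begin{equation}\label{cover}
\P\{B_L(x_0)\text{ is $E$-resonant}\}\le2L^{-N}+\sum_{\text{data}}\P(\mathcal E).
\end{equation}

Indeed, given a resonant $\om$, choose $u$ as in \eqref{Weg}. By \eqref{gap},
$\norm{\chi_\Gamma u}^2\ge\gamma-\eta$, so $\abs{u(y^1)}\ge L^{-d}$ for some
$y^1\in\Gamma\cap B_L(x_0)$. Discard the exceptional events of
Theorem~\ref{thmUC} for all centers in $\Gamma\cap B_L(x_0)$ and all radii $r_j$.
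Their union has probability at most $\exp(-c\log^2L)$. Then $\abs u\ge\theta_j$
on at least $r_j^d(\log r_j)^{-5d^2}$ sites of $\Gamma\cap B_{r_j}(y^1)$.

These sites depend on $\om$ only. By \eqref{nondeg} and the Chernoff bound,
outside conditional probability $J\exp(-cL^{1/5})$, for each $j$ at least a
fraction $\rho/2$ of them have $\abs{\om_x-\om_x'}\ge\rho$. Outside probability
$L^{-N}$ we can choose $y^2,\dots,y^N$ so that $X$ contains the unstable sites of
$\La$. Only $CNL^{-d\beta}r_j^d$ sites lie within distance $r_j'$ of $X$. So some
coset $\mathcal C_j$ contains at least $r_j^d\ell^{-2d}$ of the remaining ones.
This proves \eqref{cover}.

Fix a datum and let $\cS=\bigcup_j\cS_j$. Since $y^1\in X$ and
$r'_{j+1}>r_j+3\ell$, the $\cS_j$ are disjoint, and distinct sites of $\cS$ are
more than $2\ell$ apart. For $\eps\in\{0,1\}^{\cS}$, exchange $\om_x$ and
$\om_x'$ at the sites with $\eps_x=1$, and let $\om^\eps$ be the first component
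of the new pair. These exchanges form a group of measure preserving maps. So it
suffices to bound the fraction of those $\eps$ for which the new pair lies in
$\mathcal E$, and in doing so we may assume $(\om,\om')\in\mathcal E$. A box of
radius $\ell$ contains at most one site of $\cS$. Hence \emph{every site of
$\La\setminus X$ is good for every $\om^\eps$}.

\emph{Step 2: a reference operator.} Let
$Y=X\cup\{x\in\La:B_\ell(x)\not\subset\La\}$ and
\[
A_\eps=H_{\om^\eps}^{(\La)}-E+\xi\chi_Y .
\]
We show that $\xi\in[1,2]$ can be chosen so that
\begin{equation}\label{R}
\norm{A_\eps^{-1}}\le R:=e^{7\sqrt\ell}\quad\text{for all }\eps .
\end{equation}
Extend $\phi\in\ell^2(\La)$ by zero. Either $\abs\phi$ attains its maximum on $Y$,
or \eqref{good} applies at a maximum point. In both cases
\[
\norm\phi\le e^{2\sqrt\ell}\big(\norm{\chi_Y\phi}+\norm{A_0\phi}\big).
\]
The eigenvalues of $A_0$ can be labeled as analytic nondecreasing functions of
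$\xi$, with derivatives $\norm{\chi_Y\phi}^2$ for normalized eigenvectors $\phi$.
The derivative is thus at least $\frac14e^{-4\sqrt\ell}$ while the eigenvalue has
modulus at most $e^{-5\sqrt\ell}$. The values of $\xi$ for which some eigenvalue
is this small therefore have measure at most $8\abs\La e^{-\sqrt\ell}<1$. Fix
$\xi$ with $\norm{A_0^{-1}}\le e^{5\sqrt\ell}$.

For $x\in\cS$ the box $B_\ell(x)$ misses $Y$. So \eqref{good}, used at each such
$x$, gives
\[
\norm{A_0\phi}\le\norm{A_\eps\phi}
+M\abs\La^{1/2}\big(e^{\sqrt\ell}\norm{A_\eps\phi}+e^{-m\ell}\norm\phi\big).
\]
Since $m\ell/\sqrt\ell\to\infty$, \eqref{R} follows.

\emph{Step 3: a monotone matrix.} On $\ell^2(X)$ define
$\Phi(\eps)=\xi^{-1}-\chi_XA_\eps^{-1}\chi_X$. For $x\in\cS$, the resolvent
identity gives
\begin{equation}\label{rankone}
\nabla_x\Phi(\eps)=\frac t{1+tg(\eps)}\,vv^T,
\end{equation}
where $t=\om_x^{\eps^x}-\om_x^\eps$, $g(\eps)=A_\eps^{-1}(x,x)$ and
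$v=\chi_XA_\eps^{-1}\delta_x$. It also gives $(1+tg(\eps))(1-tg(\eps^x))=1$.
Therefore
\begin{equation}\label{denom}
(2MR)^{-1}\le\abs{1+tg(\eps)}\le2MR .
\end{equation}
If $\eps_x=\tilde\eps_x$, then $\phi=(A_\eps^{-1}-A_{\tilde\eps}^{-1})\delta_x$
solves $(H_{\om^\eps}-E)\phi=0$ on $B_\ell(x)$. By \eqref{good},
$\abs{g(\eps)-g(\tilde\eps)}\le2Re^{-m\ell}$. In view of \eqref{denom}, the sign
of the coefficient in \eqref{rankone} depends only on $x$ and $\eps_x$. So $\Phi$
has the monotonicity required in Lemma~\ref{lemSp}.

For $x\in\cS_i$ and $y\in X$, apply \eqref{iter} to $A_\eps^{-1}\delta_y$ with
$s=r_i'/2$. This gives $\abs{v(y)}\le Re^{-mr_i'/4}$. Let $\Phi_j(\eps)$ be the
value of $\Phi$ after the coordinates in $\bigcup_{i>j}\cS_i$ are set to $0$.
Then $\Phi_J=\Phi$. For $j<J$, \eqref{rankone} and \eqref{denom} give
\begin{equation}\label{trunc}
\norm{\Phi(\eps)-\Phi_j(\eps)}\le2M^2R^3\abs\La^2e^{-mL^\beta r_j/2}
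\le\theta_j^{10}.
\end{equation}

\emph{Step 4: one factor from each scale.} Suppose that the pair obtained from
$\eps$ lies in $\mathcal E$, with vector $u$. Let $f=(H_{\om^\eps}-E)u$. Since
$\chi_Yu=\chi_Xu$, we have $u=A_\eps^{-1}f+\xi A_\eps^{-1}\chi_Xu$. With $v$ as
in \eqref{rankone}, this gives
\[
\xi\Phi(\eps)\chi_Xu=\chi_XA_\eps^{-1}f,\qquad
\xi\scal{v,\chi_Xu}=u(x)-(A_\eps^{-1}f)(x).
\]
Let $w=\chi_Xu/\norm{\chi_Xu}$, and note that $L^{-d}\le\norm{\chi_Xu}\le1$. The
first identity gives $\norm{\Phi(\eps)w}\le L^dR\eta\le\theta_J^{10}$. At the
sites $x\in\cS_j$ in (ii), the second gives $\abs{\scal{v,w}}\ge\theta_j/4$, so
\[
\abs{\scal{w,\nabla_x\Phi(\eps)w}}\ge\frac{\rho\,\theta_j^2}{32MR}\ge\theta_j^3 .
\]
Put $\eta_j=2\theta_j^{10}$. By \eqref{trunc},
$\norm{\Phi_j(\eps)w}\le\eta_j$, and
$\abs{\scal{w,\nabla_x\Phi_j(\eps)w}}\ge2\sqrt{\eta_j}$ for at least
$r_j^d\ell^{-2d}$ sites $x\in\cS_j$.

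Let $\mathcal R_j$ be the set of all $\eps$ for which some unit vector has these
last two properties. We have shown that our $\eps$ lies in
$\bigcap_j\mathcal R_j$. Membership in $\mathcal R_j$ depends only on the
coordinates in $\cS_1\cup\dots\cup\cS_j$. Fix those in
$\cS_1\cup\dots\cup\cS_{j-1}$. Since $\norm{\Phi_j}\le1+R\le1/\eta_j$,
Lemma~\ref{lemSp} bounds the conditional probability of $\mathcal R_j$ by
\[
12\abs X\sqrt{\abs{\cS_j}}\;\ell^{2d}r_j^{-d}\le CN\ell^{3d}L^{-d/10}
=CN\ell^{-7d}.
\]
Thus $\P(\mathcal E)\le(CN\ell^{-7d})^J$. The sum in \eqref{cover} is then at
most $(5L)^{dN}\ell^{-5dJ}=5^{dN}L^{-dN}$. As $N\ge q+1$, the proposition follows.
\end{proof}

\subsection{The multiscale analysis}

We need a deterministic induction step and an initial estimate.

\begin{lemma}\label{lemstep}
Let $N\in\N$, let $L$ be large depending on $N$, and let $m_*(\ell)\le m\le1$.
Suppose that $B_L(x)$ does not contain $N$ sites that are $(E,\ell,m)$-bad and at
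mutual distances $>2\ell$. Suppose also that
\begin{equation}\label{NR}
\norm{(H_\om-E)\phi}\ge e^{-L^{1/3}}\norm\phi
\quad\text{for all $\phi$ supported in }B_L(x).
\end{equation}
Then $x$ is $(E,L,m-2/\ell)$-good.
\end{lemma}

\begin{proof}
Given $u$, let $a=\abs{(H_\om-E)u}_{B_L(x)}$. Let $s=L^{2/3}$,
$s_j=j(s+\ell+2)$ and $u_j=\abs u_{B_{s_j}(x)}$. The largest index $j_*$ with
$s_{j_*}\le L$ satisfies $j_*\ge L^{1/3}-2$.

The bad sites of $B_L(x)$ are covered by $N$ boxes of radius $2\ell$. So, for all
but $3N$ indices $0\le j<j_*$, every $y$ with
$\abs{\norm{y-x}_\infty-s_j}\le s+1$ is good. For such $j$, apply \eqref{NR} to
$\chi_{B_{s_j}(x)}u$. The commutator of $H_\om$ with the cutoff involves only the
values $u(y)$ with $\abs{\norm{y-x}_\infty-s_j}\le1$, and we bound these by
\eqref{iter}. We obtain
\[
u_j\le e^{2L^{1/3}}\big(a+e^{-m's}u_{j+1}\big).
\]
For the other indices use $u_j\le u_{j+1}$. Since $m's>2L^{1/3}$, iteration gives
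\[
\abs{u(x)}\le Le^{2L^{1/3}}a
+\exp\big(-(m's-2L^{1/3})(j_*-3N)\big)\abs u_{B_L(x)} .
\]
Here $Le^{2L^{1/3}}\le e^{\sqrt L}$. The product in the last exponent is at least
$m'L-(3N+4)L^{2/3}\ge(m-2/\ell)L$.
\end{proof}

\begin{lemma}\label{leminit}
Assume {\upshape(P)} or {\upshape(R)}. For every large $L_0$ there is
$E_\lambda\in(E_0,E_0+\gamma]$ with the following property. If
$L_0\le L\le L_0^{100}$ and $x\in\Z^d$, then with probability at least $1-L^{-p}$
the site $x$ is $(E,L,2m_*(L_0))$-good for all $E\in[E_0,E_\lambda]$.
\end{lemma}

\begin{proof}
Let $B=B_L(x)$ and $K'=\lceil C_4(\log L_0)^{1/d}\rceil$. Each $K'$-cell contains
at least $c(K')^d$ points of $\Gamma$. Use \eqref{nondeg} with $a=0$, and take
$C_4$ large. Then, with probability at least $1-L^{-p}$, every $K'$-cell inside
$B$ contains a site with $\om_\zeta\ge\rho$. In that case
$\Gamma'=\{\zeta:\om_\zeta\ge\rho\}\cup B^\cc$ is $(K',1)$-relatively dense, and
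Theorem~\ref{thmlift} gives
\[
H_\om^{(B)}\ge(H_0+\rho\chi_{\Gamma'})^{(B)}\ge E_0+2\delta,\qquad
\delta=\exp(-C(\log L_0)^{1/d}).
\]
Set $E_\lambda=E_0+\delta$. For $E\le E_\lambda$, the Combes--Thomas estimate
\cite[Section~11.2]{Ki} bounds $G=(H_\om^{(B)}-E)^{-1}$ by
$\abs{G(x,y)}\le2\delta^{-1}e^{-c\delta\norm{x-y}_1}$. For any $u$,
\[
u(x)=\sum_{y\in B}G(x,y)\Big(\big((H_\om-E)u\big)(y)
+\sum_{y'\notin B,\ \norm{y'-y}_1=1}u(y')\Big).
\]
Since $d\ge2$, we have $\delta/m_*(L_0)\to\infty$ as $L_0\to\infty$, and
\eqref{good} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmWeg}]
Let $L_0$ be large, and let $I=[E_0,E_\lambda]$ be given by Lemma~\ref{leminit}.
Put $m_L=2m_*(L_0)$ for $L_0\le L<L_0^{100}$, and $m_L=m_\ell-2/\ell$ for
$L\ge L_0^{100}$. The total loss is at most $4/L_0$, so
$m_*(L)\le m_*(L_0)\le m_L\le1$. Consider the statements
\begin{align}
&\P\{x\text{ is $(E,L,m_L)$-bad}\}\le L^{-q}
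\quad\text{for all }x\text{ and all }E\in I,\label{one}\\
&\P\{x\text{ and }y\text{ are both $(E,L,m_L)$-bad for some }E\in I\}\le L^{-q}
\label{two}
\end{align}
the second for all $x,y$ with $\norm{x-y}_\infty>2L$. By Lemma~\ref{leminit},
both hold with $q=p$ for $L_0\le L<L_0^{100}$.

Suppose that they hold at scale $\ell$ with exponent $p$. We show that they hold
at scale $L$ with any prescribed exponent $q$, once $L$ exceeds a threshold that
depends on $q$ but not on $L_0$. Let $N=\lceil q\rceil+d+1$.

Consider the event that, for some $E\in I$, the box $B_L(x)$ contains $2N$ sites
that are $(E,\ell,m_\ell)$-bad and at mutual distances $>2\ell$. Group these
sites in pairs. By independence and \eqref{two} at scale $\ell$, the event has
probability at most $((2L+1)^{2d}L^{-3d})^N\le L^{-N}$. Outside it, by
Lemma~\ref{lemstep}, $x$ can be $(E,L,m_L)$-bad only if \eqref{NR} fails. So
Proposition~\ref{propWeg}, with exponent $N$, gives \eqref{one}.

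Suppose that \eqref{NR} fails at the same $E\in I$ in both $B_L(x)$ and $B_L(y)$.
Then $H_\om^{(B_L(y))}$ has an eigenvalue within $e^{-L^{1/3}}$ of $E$. If $E'$
is the point of $I$ nearest to this eigenvalue, then $B_L(x)$ is $E'$-resonant.
There are at most $(2L+1)^d$ such points $E'$, and they are independent of the
variables in $B_L(x)$. By Proposition~\ref{propWeg}, the probability in
\eqref{two} is at most $(2+(2L+1)^d)L^{-N}\le L^{-q}$.

Now fix $L_0$ above the threshold for $q=p$. By induction, \eqref{one} and
\eqref{two} hold with $q=p$ for all $L\ge L_0$. Applying the step once more,
\emph{they hold for every $q$ and all $L$ large depending on $q$}.
Proposition~\ref{propWeg} then gives \eqref{Weg}.

For \eqref{dos} we may assume that $\eta$ is small. Take $L=\abs{\log\eta}$ and
$u=\chi_{[E-\eta,E+\eta]}(H_\om)\delta_x$. Then $\norm u\le1$ and
$\norm{(H_\om-E)u}\le e^{-L}$. If $x$ is $(E,L,m_L)$-good, it follows that
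$u(x)\le e^{\sqrt L-L}+e^{-m_LL}$. Now use \eqref{one}.
\end{proof}

\subsection{Localization}

\begin{proof}[Proof of Theorem~\ref{thmloc}]
Let $m=m_*(L_0)$ and $L_j=2^j$. We use \eqref{two} with $q>d$ and the
Borel--Cantelli lemma. Almost surely the following holds for each $x$ and all $j$
large depending on $x$: if $E\in I$ and $2L_j<\norm{y-x}_\infty\le4L_j$, then $x$
or $y$ is $(E,L_j,m)$-good.

Let $u$ be a polynomially bounded solution of $H_\om u=Eu$ with $E\in I$ and
$u(x)\ne0$. By \eqref{good}, $x$ is $(E,L_j,m)$-bad for all large $j$. So all the
sites $y$ above are good, and \eqref{good} shows that $u$ decays exponentially.
With respect to the spectral measure, almost every energy admits a nonzero
polynomially bounded solution \cite[Section~7]{Ki}. The first assertion follows.

Let $\{\phi_i\}$ be a real orthonormal basis of eigenfunctions for the range of
$\chi_I(H_\om)$. The supremum in \eqref{dynloc} is at most
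$\sum_i\abs{\phi_i(x)\phi_i(y)}\le1$. We may assume that $L=\norm{x-y}_\infty/3$
is large. Outside the event in \eqref{two}, each $\phi_i$ satisfies
\[
\abs{\phi_i(x)}\le e^{-mL}\sum_{z\in B_{L+1}(x)}\abs{\phi_i(z)},
\]
or the same inequality with $y$ in place of $x$. By the Cauchy--Schwarz
inequality, $\sum_i\abs{\phi_i(x)\phi_i(y)}\le2(2L+3)^de^{-mL}$ there. The event
has probability at most $L^{-q}$, so \eqref{dynloc} follows.
\end{proof}

\end{document}
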